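\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}

\begin{document}

\title{Interval exchanges, surface flows and turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weakly mixing exchanges of three intervals are not classifiable by countable structures up to measure-theoretic isomorphism. The same holds for every irreducible permutation other than a rotation, in every open set of lengths, and consequently for translation flows in every genus at least two. In genus one we reach this conclusion for Kolmogorov's smooth and real-analytic time changes of linear flows, under the optimal conditions on the frequency.
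\end{abstract}

\maketitle

\section{Introduction}

This paper deals with von Neumann's isomorphism problem \cite{vN} for three classical families of measure preserving systems: interval exchanges, translation flows, and smooth flows without fixed points on the two-torus.

We measure the difficulty of the problem by \emph{Borel reducibility}. An equivalence relation $E$ on a standard Borel space is Borel reducible to another one, $F$, when some Borel map $f$ satisfies $xEy\iff f(x)Ff(y)$. If $F$ can be taken to be isomorphism of countable structures in a countable language, then $E$ is \emph{classifiable by countable structures}. This allows real numbers, countable sets of real numbers, countable groups and countable graphs as complete invariants. It covers the classification of systems with discrete spectrum by their eigenvalues \cite{HvN}, and that of Bernoulli shifts by entropy.

Hjorth \cite{Hj01} showed that ergodic transformations as a whole have no classification of this kind, and Foreman and Weiss \cite{FW04} extended this to every generic class of them. By \cite{FRW} the isomorphism relation also fails to be Borel. (In general, neither of these two properties implies the other.) The question then becomes which natural classes of systems can still be classified; see \cite{Fo,Open,GK2}. Isomorphism is known not to be Borel for several classes of diffeomorphisms \cite{FW22,GK1,GK2}. For flows on the two-torus, Goncharuk \cite{Go} has excluded complete numerical invariants for a different relation, orbital topological equivalence.

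Interval exchanges are a natural place to hope for a positive answer, since they depend on finitely many real parameters and the simplest of them are rotations. Katok and Stepin \cite{KS} found weakly mixing exchanges of three intervals, weak mixing is typical by Avila and Forni \cite{AF}, and Chaika \cite{Ch} proved that almost every pair of interval exchanges is disjoint. These theorems show that there are many isomorphism classes, but leave room for a complete invariant. To our knowledge, classifiability by countable structures up to measure-theoretic isomorphism has remained undecided both for interval exchanges and for flows on surfaces.

Let $\Delta_d$ be the simplex of positive vectors in $\R^d$ with sum one. For $\lambda\in\Delta_d$ and a permutation $\sigma$ of $\{1,\dots,d\}$, the \emph{interval exchange} $T_{\lambda,\sigma}$ cuts $[0,1)$ into half-open intervals of lengths $\lambda_1,\dots,\lambda_d$ and translates the $i$th one to the position $\sigma(i)$. The permutation is \emph{irreducible} if it preserves no set $\{1,\dots,k\}$ with $1\leq k<d$. It is a \emph{rotation} if $\sigma(i+1)\equiv\sigma(i)+1 \pmod d$ for all $i<d$. Two ergodic systems are \emph{spectrally disjoint} if their maximal spectral types on the orthogonal complement of the constants are mutually singular.

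Let $\N=\{1,2,\dots\}$, and define the equivalence relation $E_2$ on $2^\N$ by
$$
xE_2y\iff \sum_{n=1}^\infty\frac{|x_n-y_n|}{n}<\infty .
$$
It is not classifiable by countable structures (see \S2). We will construct families $(T_x)_{x\in2^\N}$ of measure preserving systems with the following property.
\begin{itemize}
\item[$(*)$] Every $T_x$ is weakly mixing. If $xE_2y$, then $T_x$ and $T_y$ are isomorphic. Otherwise they are spectrally disjoint.
\end{itemize}

\begin{theorem}\label{main}
Let $\sigma$ be an irreducible permutation of $\{1,\dots,d\}$ which is not a rotation, and let $O\subseteq\Delta_d$ be open and non-empty. There is a continuous map $x\mapsto\lambda(x)$ from $2^\N$ to $O$ such that the exchanges $T_{\lambda(x),\sigma}$ are uniquely ergodic and satisfy $(*)$.

In particular, the weakly mixing exchanges with permutation $\sigma$ are not classifiable by countable structures, either up to isomorphism or up to unitary equivalence.
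\end{theorem}

This settles the question for every irreducible permutation. Indeed, when $\sigma$ is a rotation the ergodic exchanges are irrational rotations of the circle, and the angle up to sign is a complete invariant. The theorem applies already to the permutation that reverses three intervals. The proof also gives:

\begin{theorem}\label{flat}
In every connected component of every stratum of translation surfaces of genus at least two, $E_2$ is continuously reducible to isomorphism of ergodic vertical flows.
\end{theorem}

In genus one, translation flows are linear, but their time changes need not be. Let $\T=\R/\Z$, let $\alpha$ be irrational, and let $\tau$ be a positive smooth function on $\T^2$ of mean one. The flow $\varphi^\tau$ of the vector field $(\alpha,1)/\tau$ preserves the measure with density $\tau$. These flows were studied by Kolmogorov \cite{Ko}; see also \cite{Sh,FKW}. Write $\|\cdot\|$ for the distance to $\Z$. Then $\alpha$ is \emph{Liouville} if $\liminf_q q^p\|q\alpha\|=0$ for all $p$, and \emph{exponentially Liouville} if $\|q\alpha\|\leq e^{-\rho q}$ for some $\rho>0$ and infinitely many $q\in\N$.

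\begin{theorem}\label{smooth}
Let $\alpha$ be Liouville. There is a positive $\tau\in C^\infty(\T^2)$ of mean one such that, putting
$$
\tau_\beta(\omega,\omega')=\tfrac12\big(\tau(\omega,\omega')+\tau(\omega+\beta,\omega')\big),\qquad\beta\in\T,
$$
the flows $\varphi^{\tau_{\beta(x)}}$ satisfy $(*)$ for some continuous map $\beta:2^\N\to\T$. If $\alpha$ is exponentially Liouville, $\tau$ can be chosen real-analytic.
\end{theorem}

Thus classification by countable structures fails within a single real-analytic one-parameter family of flows on $\T^2$. Both conditions on $\alpha$ are optimal. When they fail, the cohomological equation is solved by Fourier series, and every smooth, respectively real-analytic, time change of mean one is conjugate to the linear flow, as in \cite{Ko}.

\section{A dichotomy lemma}

We first isolate a criterion for $(*)$ which applies to transformations and to flows. It combines two known techniques. One is to let a turbulent group of summable perturbations act on the parameters of an infinite construction without changing the isomorphism type, as Sasyk and T\"ornquist \cite{ST} did for Araki-Woods factors. The other is to separate spectra by weak limits of the Koopman operators, as in \cite{KS,Ch}.

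Let $G$ be $\Z$ or $\R$. If $U$ is a unitary representation of $G$ and $\Phi$ is a bounded Borel function on the dual group $\widehat G$, then $\Phi(U)$ is the operator given by the spectral theorem. For $x\in2^\N$ define $\tilde x\in 2^\N$ by $\tilde x_{2n}=x_n$ and $\tilde x_{2n-1}=1$. Clearly $xE_2y$ if and only if $\tilde xE_2\tilde y$.

\begin{lemma}\label{criterion}
Let $(T_x)_{x\in2^\N}$ be ergodic probability preserving actions of $G$, with Koopman representations $U_x$ on the functions of mean zero. Let $(t_n)$ be a sequence in $G$, and let $Q:\widehat G\to\C$ be continuous with $\operatorname{Re}Q\leq0$. Assume:
\begin{enumerate}
\item[(a)] If $xE_2y$, then $T_x$ and $T_y$ are isomorphic.
\item[(b)] If $x\in 2^\N$, and $F_k\subseteq\N$ are finite non-empty sets with $\min F_k\to\infty$ and $\sum_{n\in F_k}x_n/n\to\theta<\infty$, then
$$
U_x\Big(\sum_{n\in F_k}t_n\Big)\longrightarrow e^{\theta Q}(U_x)\quad\text{weakly}.
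$$
\item[(c)] The set $K=\{\chi:\operatorname{Re}Q(\chi)=0\}$ is finite, and no non-trivial $\chi\in K$ satisfies $\chi(t_n)\to1$.
\end{enumerate}
Then the family $(T_{\tilde x})_{x\in2^\N}$ satisfies $(*)$.
\end{lemma}

\begin{proof}
Every set $A\subseteq\N$ with $\sum_{n\in A}1/n=\infty$ contains finite sets $F_k$ with $\min F_k\to\infty$ and $\sum_{n\in F_k}1/n\to1$. Suppose $\chi$ is an eigenvalue of $U_{\tilde x}$. Applying (b) to such sets of odd numbers gives $|e^{Q(\chi)}|=1$, so $\chi\in K$. Applying (b) to $F_k=\{k\}$ gives $\chi(t_k)\to1$. By (c), $\chi$ is trivial, which contradicts ergodicity. Hence $T_{\tilde x}$ is weakly mixing.

It follows that the finite set $K$ is null for the spectral measure of $U_{\tilde x}$. So the normal operator $1-e^Q(U_{\tilde x})$ is injective, and therefore has dense range.

Now let $x$ and $y$ be inequivalent. Interchanging them if necessary, we can choose the sets $F_k$ above inside $\{n:\tilde x_n=1,\ \tilde y_n=0\}$. Along the times $\sum_{n\in F_k}t_n$, the representation $U_{\tilde x}$ converges weakly to $e^Q(U_{\tilde x})$, while $U_{\tilde y}$ converges to $1$. Any bounded $V$ with $VU_{\tilde x}(t)=U_{\tilde y}(t)V$ for all $t$ then satisfies $V(1-e^Q(U_{\tilde x}))=0$, so $V=0$. This is spectral disjointness. The remaining part of $(*)$ is (a).
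\end{proof}

\subsection*{The relation $E_2$ and turbulence}
Let a Polish group act continuously on a Polish space. Given an open neighbourhood $N$ of a point $x$ and a neighbourhood $V$ of the identity, the \emph{local orbit} of $x$ consists of the points reached from $x$ by finitely many moves in $V$ without leaving $N$. The action is \emph{turbulent} if all orbits are dense and meagre and all local orbits are somewhere dense. By Hjorth's theorem \cite[Theorem 3.18]{Hj00}, the orbit equivalence relation of a turbulent action is not classifiable by countable structures.

The relation $E_2$ is a standard example. It is induced by the translation action on $(\Z/2\Z)^\N$ of the subgroup $\{g:\sum g_n/n<\infty\}$, which is Polish for the norm $\sum g_n/n$. This subgroup is dense and meagre. If $N$ and $V$ are given and $L$ is large, the coordinates of $x$ beyond $L$ can be changed one at a time by moves in $V$ that stay in $N$. So the local orbit is dense in a cylinder set.

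\section{Proof of the main theorem}

Fix integers $h,r,z$ such that
\begin{equation}\label{data}
h,\ h+r,\ z\geq1,\qquad r\neq0,\qquad \gcd(h,r,z)=1 .
\end{equation}
Unless otherwise indicated, implied constants in this section depend only on these three numbers. For a positive vector $v=(\xi,\eta,\zeta)$ put $|v|=\xi+\eta+\zeta$, and let $R_v$ be the rotation $t\mapsto t+\zeta\bmod|v|$ of $[0,|v|)$. Label the intervals
$$
[0,\xi),\qquad[\xi,\xi+\eta),\qquad[\xi+\eta,|v|)
$$
by the letters $X,Y,Z$. Let $S_v$ be the tower transformation over $R_v$ with heights $h$, $h+r$, $z$ over these intervals. It moves each point up one floor, and sends the top floor to the base by means of $R_v$.

We will define vectors $v(x)$ such that the orbits of $S_{v(x)}$ consist, at level $n$, of long runs of blocks of lengths $h_n$ and $h_n+r$. The digit $x_n$ decides whether a proportion of about $1/n$ of the orbit is filled with blocks of the first or of the second kind, and this choice affects none of the lengths. We first show that summable changes of $x$ preserve the isomorphism type. Next we compute the weak limits required by Lemma \ref{criterion}. Finally, Rauzy induction will place these towers among the exchanges with any prescribed permutation.

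Approximation by two cycles of nearly equal lengths goes back to Katok and Stepin \cite{KS}. For step cocycles over a fixed rotation, the role of summable changes of digits was discovered by Veech \cite{Ve69}; see also \cite{GP}.

For integers $u,m\geq1$ let
$$
M(u,m)=\begin{pmatrix}u+1&u&u\\ m&m+1&m\\ 1&1&1\end{pmatrix}.
$$
This matrix has determinant one.

\begin{lemma}\label{induce}
Let $v=M(u,m)v'$ with $v'$ positive. The first return map of $R_v$ to $[0,|v'|)$ is $R_{v'}$. Before returning, the three intervals of $R_{v'}$ sweep out $[0,|v|)$, with the itineraries
\begin{equation}\label{subst}
X\mapsto X^{u+1}Y^mZ,\qquad Y\mapsto X^uY^{m+1}Z,\qquad Z\mapsto X^uY^mZ .
\end{equation}
\end{lemma}

\begin{proof}
Write $v'=(\xi',\eta',\zeta')$. Then $\zeta=|v'|$, $\xi=u\zeta+\xi'$ and $\eta=m\zeta+\eta'$. A point $t\in[0,\zeta)$ runs through $t,t+\zeta,t+2\zeta,\dots$ until it enters the interval $Z$, and then returns to $[0,\zeta)$. These progressions partition $[0,|v|)$. The number of terms less than $\xi$ is $u+1$ if $t<\xi'$, and $u$ otherwise. The number less than $\xi+\eta$ is $u+m+1$ if $t<\xi'+\eta'$, and $u+m$ otherwise. This gives \eqref{subst}. The point of return is $t+\zeta'$ if $t<\xi'+\eta'$, and $t-\xi'-\eta'$ otherwise.
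\end{proof}

Put $h_1=h$, $z_1=z$, and
$$
\ell_n=2^nh_n(h_n+r),\qquad z_{n+1}=n\ell_n+2h_n+r+z_n,\qquad h_{n+1}=z_{n+1}+h_n .
$$
Then
\begin{equation}\label{growth}
h_n/h_{n+1}\leq h_n/\ell_n\leq2^{-n},
\end{equation}
and for $n\geq2$ the numbers $h_n$, $h_n+r$, $z_n$ lie between $h_n/2$ and $h_n+|r|$. For $x\in2^\N$ define
$$
u_n=1+(n-x_n)2^n(h_n+r),\qquad m_n=1+x_n2^nh_n,\qquad M_n=M(u_n,m_n).
$$
The sum $u_nh_n+m_n(h_n+r)$ equals $n\ell_n+2h_n+r$ for both values of $x_n$. Hence, for every $x$,
\begin{equation}\label{heights}
(h_n,\ h_n+r,\ z_n)\,M_n=(h_{n+1},\ h_{n+1}+r,\ z_{n+1}).
\end{equation}

By \eqref{heights}, the columns of $M_1\cdots M_n$ have norms comparable to $h_{n+1}$. The first two differ from the third by columns of $M_1\cdots M_{n-1}$. So the nested cones $M_1\cdots M_n[0,\infty)^3$ have angular diameter $O(2^{-n})$. Their intersection contains exactly one vector $v(x)$ with $|v(x)|=1$, and $x\mapsto v(x)$ is continuous.

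Define $v_1=v(x)$ and $v_{n+1}=M_n^{-1}v_n$. These vectors are non-negative and non-zero, hence positive since $v_n=M_nv_{n+1}$, and $|v_n|\to0$. By Lemma \ref{induce} the return times of $R_{v(x)}$ to $[0,|v_n|)$ are unbounded, so this rotation is irrational. Therefore
$$
S_x:=S_{v(x)}
$$
has a unique invariant Borel probability measure $\mu_x$, the normalized Lebesgue measure on its space $W_x$.

By Lemma \ref{induce} and \eqref{heights}, $W_x$ is the disjoint union of three \emph{towers of level $n$}. Their bases are the three intervals of $R_{v_n}$, and their heights are $h_n$, $h_n+r$, $z_n$. The \emph{address} $a_n^x(\omega)$ of a point $\omega\in W_x$ is the letter of its tower of level $n$ together with the number of its floor. The set $P_n$ of possible addresses does not depend on $x$. We have
$$
a_n^x=p_n^{x_n}\circ a^x_{n+1},
$$
where the two maps $p_n^0,p_n^1:P_{n+1}\to P_n$ are read off from \eqref{subst}.

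The floors are half-open intervals whose lengths tend to zero with $n$. So $\omega\mapsto(a_n^x(\omega))_n$ is a Borel injection of $W_x$ into the inverse limit $P^x$ of the maps $p_n^{x_n}$. It omits only countably many points. Indeed, a decreasing sequence of floors has empty intersection only if their right endpoints are eventually constant, and such a sequence is determined by one of its terms.

\begin{lemma}\label{iso}
If $xE_2y$, then $S_x$ and $S_y$ are isomorphic.
\end{lemma}

\begin{proof}
Changing $x_n$ from $0$ to $1$ replaces, in each word of \eqref{subst}, the last $2^n(h_n+r)$ letters $X$ by $2^nh_n$ letters $Y$. Both strings account for exactly $\ell_n$ floors. Hence $p_n^0=p_n^1$ outside a set $D_n\subseteq P_{n+1}$ consisting of $\ell_n$ floors of each tower. Every tower of level $n+1$ has height at least $n\ell_n$, so
$$
\mu_x\{\omega:a^x_{n+1}(\omega)\in D_n\}\leq1/n .
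$$
Apply the Borel-Cantelli lemma to the indices with $x_n\neq y_n$. For almost every $\omega$ we obtain $p_n^{y_n}(a^x_{n+1}(\omega))=a_n^x(\omega)$ for all large $n$. Thus there is a unique element of $P^y$ which agrees with $(a^x_n(\omega))_n$ for all large $n$.

This assignment is Borel. It is injective, because an element of $P^x$ is determined by any of its tails. Since $\mu_x$ has no atoms, we get an injective Borel map $\Psi$ from a conull subset of $W_x$ into $W_y$ such that
$$
a_n^y(\Psi\omega)=a_n^x(\omega)\quad\text{for all large }n.
$$
The top floors of level $n$ have total measure $O(1/h_n)$. So, almost surely, this common address is not a top floor when $n$ is large. In that case $S_x$ and $S_y$ both raise it by one floor. Hence $\Psi S_x\omega$ and $S_y\Psi\omega$ have the same addresses at all large levels, and are equal. Finally $\Psi_*\mu_x$ is $S_y$-invariant, so it is $\mu_y$.
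\end{proof}

We turn to the weak limits. The next lemma says that $S_x^{h_n}$ behaves like $S_x^{-r}$ with probability $x_n/n$, and like the identity otherwise.

\begin{lemma}\label{step}
Let $n\geq2$, and let $f,g$ be functions of the address $a^x_{n-1}$ with $|f|,|g|\leq1$. Put $c(s)=\int (f\circ S_x^s)\,\bar g\,d\mu_x$. Then for all $s\in\Z$,
$$
c(s+h_n)=\Big(1-\frac{x_n}n\Big)c(s)+\frac{x_n}n\,c(s-r)+O\Big(2^{-n}+\frac{|s|}{h_n}\Big).
$$
\end{lemma}

\begin{proof}
Write $\delta=2^{-n}+|s|/h_n$. For a word $w=w_0\cdots w_{L-1}$ over the alphabet $P_{n-1}$ let
$$
c_w(s)=\frac1L\sum_{i:\ 0\leq i,\,i+s<L}f(w_{i+s})\overline{g(w_i)} .
$$
A tower of level $n$ or $n+1$, read from bottom to top, spells such a word. The mean of $(f\circ S_x^s)\bar g$ over that tower is $c_w(s)+O(|s|/L)$.

Let $X_n,Y_n,Z_n$ be the words of the towers of level $n$. By \eqref{subst}, $Z_n$ is obtained from $X_n$, and also from $Y_n$, by deleting one subword of length $O(h_{n-1})$. Such a deletion affects $O(h_{n-1}+|s|)$ terms of the sum above. Hence $c_{X_n}(s)$, $c_{Y_n}(s)$ and $c_{Z_n}(s)$ differ by $O(\delta)$. Averaging over the three towers shows that each of them is $c(s)+O(\delta)$. Since $|r|/h_n=O(2^{-n})$, the same holds at $s-r$. In particular
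\begin{equation}\label{same}
c_{X_n}(s)=c(s)+O(\delta),\qquad c_{Y_n}(s-r)=c(s-r)+O(\delta).
\end{equation}

A tower of level $n+1$ spells a word $w=X_n^uY_n^mZ_n$ with $u\in\{u_n,u_n+1\}$ and $m\in\{m_n,m_n+1\}$. Its length is $n\ell_n+O(h_n)$, of which the copies of $Y_n$ occupy $x_n\ell_n+O(h_n)$. If the positions $i$ and $i+s$ lie in the same copy of $X_n$, other than the last one, then $w_{i+s+h_n}=w_{i+s}$. If $i$ and $i+s-r$ lie in the same copy of $Y_n$, other than the last one, then $w_{i+s+h_n}=w_{i+s-r}$, because $Y_n$ has length $h_n+r$. The remaining positions $i$ form a proportion $O(\delta)$ of the word. Using \eqref{growth}, we get
$$
c_w(s+h_n)=\Big(1-\frac{x_n}n\Big)c_{X_n}(s)+\frac{x_n}n\,c_{Y_n}(s-r)+O(\delta).
$$
Now insert \eqref{same} and average over the three towers of level $n+1$. The additional error is $O((|s|+h_n)/h_{n+1})=O(\delta)$.
\end{proof}

\begin{lemma}\label{poisson}
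The family $(S_x)$ satisfies condition {\rm(b)} of Lemma \ref{criterion}, with $t_n=h_n$ and with $Q(\kappa)=\kappa^{-r}-1$ on the unit circle.
\end{lemma}

\begin{proof}
Let $x$, $F_k$ and $\theta$ be as in (b). Functions of a single address are dense in $L^2(\mu_x)$. So it is enough to consider $f,g$ bounded by $1$ and depending only on $a_N^x$ for some $N$. Define $c(s)$ as before. Take $k$ so large that $F=F_k$ satisfies $\min F>N$ and $\sum_{n\in F}x_n/n\leq\theta+1$.

Let $b_n$, $n\in F$, be independent $\{0,1\}$-valued random variables with means $x_n/n$, and put
$$
s_n=\sum_{j\in F,\ j<n}h_j-r\sum_{j\in F,\ j>n}b_j .
$$
Then $s_n$ is independent of $b_n$, and $\mathbb E|s_n|\leq2h_{n-1}+|r|(\theta+1)$. Lemma \ref{step} gives
$$
\big|\mathbb E\,c(s_n+h_n)-\mathbb E\,c(s_n-rb_n)\big|\leq C2^{-n},
$$
where $C$ depends only on $h,r,z,\theta$. If $n'$ is the predecessor of $n$ in $F$, then $s_n-rb_n=s_{n'}+h_{n'}$. So these estimates telescope to
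$$
\Big|c\Big(\sum_{n\in F}h_n\Big)-\mathbb E\,c\Big(-r\sum_{n\in F}b_n\Big)\Big|\leq C2^{1-\min F}.
$$
As $k\to\infty$, the law of $\sum_{n\in F_k}b_n$ converges to the Poisson law of mean $\theta$. Since $c$ is bounded,
$$
c\Big(\sum_{n\in F_k}h_n\Big)\longrightarrow e^{-\theta}\sum_{j\geq0}\frac{\theta^j}{j!}\,c(-rj)=\big\langle e^{\theta(U^{-r}-1)}f,g\big\rangle,
$$
where $Uf=f\circ S_x$.
\end{proof}

\begin{theorem}\label{towers}
The family $(S_{\tilde x})_{x\in2^\N}$ satisfies $(*)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{iso} and \ref{poisson}, only condition (c) of Lemma \ref{criterion} remains. Here $K=\{\kappa:\kappa^r=1\}$, which is finite because $r\neq0$. If $\kappa\in K$ and $\kappa^{h_n}\to1$, then for large $n$ we have $\kappa^{h_n}=1$ and $\kappa^{z_n}=\kappa^{h_n-h_{n-1}}=1$. The matrices in \eqref{heights} are unimodular, so $\gcd(h_n,r,z_n)=\gcd(h,r,z)=1$. Hence $\kappa=1$.
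\end{proof}

\begin{remark}\label{three}
Consider the exchange that reverses the order of three intervals $a,b,c$ of lengths $\xi,\eta,\xi+\zeta$. Its first return map to $[0,\xi+\eta+\zeta)$ is $R_v$, and the itineraries of $X,Y,Z$ are $ac$, $b$, $c$. So the tower over this exchange with heights $H_a,H_b,H_c$ is $S_v$, with
$$
h=H_a+H_c,\qquad r=H_b-H_a-H_c,\qquad z=H_c .
$$
The exchange itself corresponds to $(h,r,z)=(2,-1,1)$. Thus Theorem \ref{towers} already shows that exchanges of three intervals are not classifiable by countable structures.
\end{remark}

To treat all permutations we use Rauzy induction \cite{Ra,Ve82}, of which \cite{Vi,Yo} give full accounts. Write an irreducible permutation $\sigma$ as two rows of $d$ letters, giving the order of the intervals before (top) and after (bottom) the exchange. Let $\Omega=\Omega_\sigma$ be the antisymmetric matrix with $\Omega_{ij}=1$ if $i$ precedes $j$ in the top row and follows it in the bottom row, and with $\Omega_{ij}=0$ if the two rows order $i$ and $j$ alike. For non-zero $\lambda\in[0,\infty)^d$ and $H\in\N^d$, let $T(\sigma,\lambda,H)$ be the tower over the exchange with height $H_i$ over the interval $i$. Empty intervals are allowed.

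In a \emph{Rauzy move} $\sigma\to\sigma'$, the last letter $i$ of one row \emph{wins} and the last letter $j$ of the other row \emph{loses}. The loser is moved within that other row to the place just after $i$. The matrix of the move is $B=1+E_{ij}$, where $E_{ij}$ is the matrix unit. The exchange with data $(\sigma',\lambda')$ is the first return map of the one with data $(\sigma,B\lambda')$ to an initial interval, also when some entries of $\lambda'$ vanish. Consequently
\begin{equation}\label{rauzy}
T(\sigma,B\lambda',H)\cong T(\sigma',\lambda',B^{\mathsf T}H),\qquad\Omega_{\sigma'}=B^{\mathsf T}\Omega_\sigma B,
\end{equation}
the conjugacy being a bijective piecewise translation. So a move adds the height of the winner to that of the loser. Formula \eqref{rauzy} extends to finite paths of moves, with $B$ the product of their matrices. We need two standard facts.
\begin{enumerate}
\item[(R1)] For every non-empty open $O\subseteq\Delta_d$, some path starting at $\sigma$ has a matrix which maps $[0,\infty)^d\setminus\{0\}$ into the cone over $O$. Indeed, for almost every $\lambda$ the image cones along the Rauzy path of $\lambda$ decrease to the ray through $\lambda$ \cite{Ma,Ve82}.
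\item[(R2)] From every irreducible permutation some path leads to a \emph{standard} one, in which the first letter of each row is the last letter of the other \cite{Ra}.
\end{enumerate}

Regard $\Omega$ as a $2$-form and $H$ as a $1$-form on $\R^d$. The coefficients of $\Omega\wedge H$ are $\Omega_{ij}H_k+\Omega_{jk}H_i+\Omega_{ki}H_j$.

\begin{prop}\label{general}
Let $\sigma$ be irreducible, and let $H\in\N^d$ satisfy $\gcd(H)=1$ and $\Omega_\sigma\wedge H\neq0$. For every non-empty open $O\subseteq\Delta_d$ there is a continuous $\lambda:2^\N\to O$ such that the transformations $T(\sigma,\lambda(x),H)$ are uniquely ergodic and satisfy $(*)$.
\end{prop}

\begin{proof}
By \eqref{rauzy}, both hypotheses on $H$ are preserved by Rauzy moves. Follow a path given by (R1), and then one given by (R2), keeping the names $\Omega$ and $H$ for the current data. The top row now reads $a\cdots c$ and the bottom row reads $c\cdots a$. Call the other letters \emph{inner}, and put $r_b=H_b-H_a-H_c$ for every inner letter $b$. We claim that further moves, ending at the same permutation, achieve
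\begin{equation}\label{goal}
\gcd(H_a,H_c)=1,\qquad r_b\neq0\ \text{ for some inner }b .
\end{equation}

Given an inner letter $e$ and $m\geq1$, consider the following loop. First $c$ wins until $e$ is last in the bottom row. Then $e$ wins until every letter after $e$ in the top row has lost $m$ times. Then $c$ wins until the bottom row is restored. Referring to the original rows, the effects of the three stages are these:
\begin{enumerate}
\item[(i)] $H_c$ is added to the heights of the letters after $e$ in the bottom row;
\item[(ii)] $mH_e$ is added for the letters after $e$ in the top row;
\item[(iii)] $H_c+mH_e$ is added for $e$ and for the inner letters before $e$ in the bottom row.
\end{enumerate}
The new values are therefore
$$
H_a'=H_a+H_c,\qquad H_c'=H_c+mH_e,\qquad r_b'=r_b+m\,\Omega_{eb}H_e .
$$

Suppose $g=\gcd(H_a,H_c)>1$. Since $\gcd(H)=1$, some inner $e$ has $g'=\gcd(g,H_e)<g$. Let $m$ be the product of the primes that divide $(H_a+H_c)/g'$ but not $H_c/g'$. Then $\gcd(H_a',H_c')=g'$. Repeating this step, we obtain $\gcd(H_a,H_c)=1$.

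Suppose that at this point all $r_b$ vanish. Let $\phi$ be the sum of all coordinate forms except that of $c$, and $\psi$ the sum of all except that of $a$. Then $H=H_a\phi+H_c\psi$. If $\Omega_{eb}=0$ for all inner $e$ and $b$, then $\Omega=\phi\wedge\psi$ and so $\Omega\wedge H=0$, which is excluded. Hence $\Omega_{eb}\neq0$ for some inner $e,b$. The loop for $e$ with $m=H_a+H_c$ then makes $r_b'\neq0$ and keeps $\gcd(H_a',H_c')=1$. This proves the claim.

By \eqref{goal}, the numbers $(h,r,z)=(H_a+H_c,r_b,H_c)$ satisfy \eqref{data}. Let $v(\tilde x)=(\xi,\eta,\zeta)$ be the vector constructed for them. Let $\lambda'(x)$ give the lengths $\xi,\eta,\xi+\zeta$ to $a,b,c$, and length zero to all other letters. Let $\lambda(x)$ be the normalization of $B\lambda'(x)$, where $B$ is the matrix of the whole path. Then $\lambda$ is continuous, and takes values in $O$ by (R1). By \eqref{rauzy} and Remark \ref{three}, the tower with the original permutation and heights and with lengths $\lambda(x)$ is conjugate to $S_{\tilde x}$ by a Borel bijection. Theorem \ref{towers} completes the proof.
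\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Proposition \ref{general} with $H=(1,\dots,1)$, so we must check that $\Omega\wedge H\neq0$. Number the letters as in the top row. If $\Omega\wedge H=0$, then $\Omega_{ij}=w_i-w_j$, where $w_i=\Omega_{i1}\in\{0,-1\}$. Since $\Omega_{ij}\geq0$ for $i<j$, the sequence $(w_i)$ is non-increasing. So for some $k$, the pairs reversed by $\sigma$ are exactly those with $i\leq k<j$. This makes $\sigma$ a rotation, contrary to the hypothesis.

By $(*)$, the map $\lambda$ reduces $E_2$ both to isomorphism and to unitary equivalence. The last assertion now follows from \S2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Fix a component of a stratum in genus $g\geq2$. Veech's zippered rectangles construction \cite{Ve82,Yo} provides an irreducible $\sigma$, with $\Omega_\sigma$ of rank $2g$, and a non-empty open cone of positive vectors in the range of $\Omega_\sigma$, with the following property. For $H$ in this cone and any $\lambda\in\Delta_d$, the special flow over $T_{\lambda,\sigma}$ with roof $H_i$ over the interval $i$ is the vertical flow of a surface in the component, and this surface depends continuously on $\lambda$.

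The range of $\Omega_\sigma$ is a rational subspace, so we may choose $H\in\N^d$ with $\gcd(H)=1$. If $\Omega_\sigma\wedge H$ were zero, then $\Omega_\sigma$ would be of the form $H\wedge\psi$ and have rank at most two. So Proposition \ref{general} applies. The vertical flow for $\lambda(x)$ is the suspension of $T(\sigma,\lambda(x),H)$ with constant roof $1$. It is ergodic, and almost every ergodic component of its time-one map is isomorphic to $T(\sigma,\lambda(x),H)$. Hence two of these flows are isomorphic exactly when the transformations are, that is, when $xE_2y$.
\end{proof}

\section{Time changes of linear flows}

We now prove Theorem \ref{smooth}. The time change is a lacunary series of coboundaries, of the kind used in \cite{Sh,FKW}, and Gaussian limits take the place of the Poisson limits of \S3.

Let $\alpha$ be Liouville and put $q_0=1$. Choose positive integers $q_1,t_1,q_2,t_2,\dots$, in this order, so that
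\begin{gather*}
q_n\geq2^nq_{n-1},\qquad\|q_n\alpha\|\leq2^{-n-4}q_n^{-n},\qquad(t_1+\dots+t_{n-1})\|q_n\alpha\|\leq2^{-n},\\
\Big\|t_n\alpha-\frac1{2q_n}\Big\|\leq\frac{2^{-n}}{q_n}.
\end{gather*}
If $\alpha$ is exponentially Liouville, require also $\|q_n\alpha\|\leq e^{-\rho q_n}$. Let $p_n$ be the integer nearest to $q_n\alpha$, and define
$$
\tau(\omega,\omega')=1+\sum_{n=1}^\infty\frac{2\pi(q_n\alpha-p_n)}{\sqrt n}\cos2\pi(q_n\omega-p_n\omega').
$$
This function is positive, smooth and of mean one. It is real-analytic in the exponentially Liouville case. Put
$$
\psi_n(\omega)=\frac{\sin2\pi q_n\omega}{\sqrt n},\qquad
f_x(\omega)=1+\sum_{n=1}^\infty x_n\big(\psi_n(\omega+\alpha)-\psi_n(\omega)\big).
$$
Each $f_x$ is positive and continuous, with mean one. Let $T_x$ be the special flow with roof $f_x$ over the rotation by $\alpha$. It is ergodic. We will use the standard fact that two roofs which differ by a measurable coboundary give isomorphic special flows.

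For $F\subseteq\N$ let $\beta_F=\sum_{j\in F}t_j\alpha\in\T$. The sum converges, and depends continuously on $F$, because $\|t_j\alpha\|\leq1/q_j$.

\begin{lemma}\label{signs}
If $F\subseteq\{N,N+1,\dots\}$, then
$$
\sum_{n=1}^\infty\ \sup_\omega\big|\psi_n(\omega+\beta_F)-(-1)^{1_F(n)}\psi_n(\omega)\big|\leq2\pi\sum_{j\geq N}(j+2)2^{-j}.
$$
\end{lemma}

\begin{proof}
The left side is at most $2\pi\sum_n\|q_n\beta_F-\frac121_F(n)\|$. Expand $q_n\beta_F$ as the sum of $q_nt_j\alpha$ over $j\in F$. For fixed $n$, the terms with $j<n$ contribute at most $2^{-n}$ in total, and occur only if $n>N$. The term with $j=n$ is within $2^{-n}$ of $\frac12$. For fixed $j$, each $n<j$ contributes at most $q_n/q_j\leq2^{-j}$. Adding these three bounds gives the lemma.
\end{proof}

\begin{lemma}\label{gauss}
The family $(T_x)$ satisfies condition {\rm(b)} of Lemma \ref{criterion}, with the times $t_n$ above and with $Q(a)=-a^2$ at the character $t\mapsto e^{iat}$.
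\end{lemma}

\begin{proof}
Let $x$, $F_k$ and $\theta$ be as in (b), and put $s_k=\sum_{n\in F_k}t_n$. Then $s_k\alpha=\beta_{F_k}\to0$ in $\T$. By Lemma \ref{signs},
\begin{align*}
D_k(\omega):=\sum_{j=0}^{s_k-1}f_x(\omega+j\alpha)-s_k
&=\sum_nx_n\big(\psi_n(\omega+\beta_{F_k})-\psi_n(\omega)\big)\\
&=-2\sum_{n\in F_k}x_n\psi_n(\omega)+o(1),
\end{align*}
uniformly in $\omega$. We claim that the law of $(\omega,D_k(\omega))$ converges to the product of Lebesgue measure and the centred Gaussian measure $\gamma$ of variance $2\theta$. This is a form of the central limit theorem of Salem and Zygmund \cite{SZ}, which is easy to prove in our situation.

If $A$ is $C^1$ and $B$ is continuous on $\T$, then replacing $A$ by its mean on each interval $[j/q,(j+1)/q)$ shows that
$$
\Big|\int A(\omega)B(q\omega)\,d\omega-\int A\int B\Big|\leq\frac{\sup|A'|\,\sup|B|}q .
$$
Fix $l\in\Z$ and $a\in\R$. Use this inequality to split off the factors of $e^{2\pi il\omega}\prod_{n\in F_k}e^{-2iax_n\psi_n(\omega)}$, starting with the largest $n$. At step $n$ the remaining product has derivative $O(q_{n-1})$, so the error is $O(2^{-n})$, with constants depending on $l$ and $a$. Moreover
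$$
\int e^{-2iax_n\psi_n}=1-a^2x_n/n+O(n^{-2}).
$$
Hence $\int e^{2\pi il\omega+iaD_k(\omega)}d\omega$ tends to $0$ if $l\neq0$, and to $e^{-\theta a^2}$ if $l=0$. The claim follows.

The flow $T_x$ is translation in the second coordinate on the compact quotient of $\T\times\R$ by $(\omega,u+f_x(\omega))\sim(\omega+\alpha,u)$. For continuous functions $g_1,g_2$ on this quotient,
$$
\langle g_1\circ T_x^{s_k},g_2\rangle=\int_\T\int_0^{f_x(\omega)}g_1\big(\omega+\beta_{F_k},\,u-D_k(\omega)\big)\,\overline{g_2(\omega,u)}\,du\,d\omega .
$$
The inner integral is a bounded continuous function of $(\omega,\beta_{F_k},D_k(\omega))$. By the claim, the expression converges to $\int\langle g_1\circ T_x^{-s},g_2\rangle\,d\gamma(s)$. Since $\int e^{-ias}d\gamma(s)=e^{-\theta a^2}$, this is the required limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
If $xE_2y$, then the orthogonal series $\psi=\sum(x_n-y_n)\psi_n$ converges in $L^2(\T)$, and $f_x-f_y=\psi(\cdot+\alpha)-\psi$. So $T_x$ and $T_y$ are isomorphic, which is condition (a) of Lemma \ref{criterion}. Condition (b) is Lemma \ref{gauss}, and (c) holds because $K=\{0\}$. Thus $(T_{\tilde x})$ satisfies $(*)$.

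The circle $\omega'=0$ is a cross-section for $\varphi^{\tau_\beta}$, on which the return map is the rotation by $\alpha$. The return time is
$$
\int_0^1\tau_\beta(\omega+u\alpha,u)\,du=1+\sum_n\big(\chi_n(\omega+\alpha)-\chi_n(\omega)\big),
$$
where $\chi_n=\frac12\big(\psi_n+\psi_n(\cdot+\beta)\big)$. Take $\beta=\beta(x):=\beta_F$ with $F=\{n:\tilde x_n=0\}$. This is continuous in $x$. By Lemma \ref{signs} the series $\sum(\chi_n-\tilde x_n\psi_n)$ converges uniformly, so the return time differs from $f_{\tilde x}$ by a coboundary. Hence $\varphi^{\tau_{\beta(x)}}$ is isomorphic to $T_{\tilde x}$.
\end{proof}

\begin{remarks}
1. By $(*)$, the maps in Theorems \ref{main} and \ref{smooth} reduce $E_2$ to every equivalence relation lying between isomorphism and unitary equivalence. Weak isomorphism is one such relation.

\medskip

2. Theorem \ref{main} excludes a classification by countable structures on every non-empty open set of lengths. It does not exclude one on a set of full Lebesgue measure, since our parameters have very special arithmetic properties.

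\medskip

3. For $d\geq4$ our exchanges are towers over exchanges of three intervals, and their Rauzy induction stops after finitely many steps. So, although minimal and uniquely ergodic, they do not satisfy Keane's condition. We do not know whether that condition can be added to Theorem \ref{main} for every permutation.
\end{remarks}

\end{document}
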